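\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsfonts,amsthm,amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage{microtype}
\usepackage{titlesec}
\usepackage[hidelinks]{hyperref}

\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection}{0.5em}{}[.]
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Ret}{\operatorname{Ret}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ab}{\mathrm{ab}}
\numberwithin{equation}{section}

\title{On hereditarily just-infinite groups of intermediate growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

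\begin{document}
\maketitle

\begin{abstract}
We construct finitely generated residually finite hereditarily just-infinite groups of intermediate growth, answering a question of Grigorchuk. The examples can be taken to be torsion, and their profinite completions are products of alternating groups. More generally, every finitely generated residually finite group of subexponential growth embeds in such a group, and there is a corresponding embedding theorem for amenable groups. The groups are obtained by inflating finite tiles along a small boundary. Returns to this boundary determine which relations survive an inflation and bound the growth, while a Houghton-type gluing at finitely many points forces normal closures to have finite index. A variant embeds every finitely generated residually finite group of subexponential growth in a simple group of intermediate growth.
\end{abstract}

\medskip
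\noindent\textbf{2020 Mathematics Subject Classification.} Primary 20F69, 20E26; Secondary 20E32, 20F50, 43A07.

\noindent\textbf{Keywords.} Intermediate growth, hereditarily just-infinite groups, residual finiteness, tile inflation, boundary returns, Houghton groups.

\tableofcontents

\section{Introduction}
Let $G$ be a group with a finite symmetric generating set, and let $v_G(n)$ be the number of its elements of length at most $n$. The growth of $G$ is \emph{subexponential} if $v_G(n)^{1/n}\to1$, and \emph{intermediate} if, in addition, $v_G$ is not bounded by a polynomial. An infinite group is \emph{just-infinite} if its nontrivial normal subgroups have finite index. It is \emph{hereditarily just-infinite} if all its subgroups of finite index are just-infinite. Infinite simple groups satisfy this condition trivially, and residual finiteness is therefore often included in the definition. We always state it explicitly.

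Every infinite finitely generated group has a just-infinite quotient. By the work of Wilson \cite{Wil71} and Grigorchuk \cite{Gri00}, such a quotient belongs to one of three classes. It is a branch group, or virtually a finite power of a simple group, or virtually a finite power of a residually finite hereditarily just-infinite group. Growth does not increase under quotients, and this trichotomy underlies Grigorchuk's reduction of his gap conjecture \cite{Gri14a}. The first group of intermediate growth \cite{Gri80,Gri84} is a just-infinite branch group. Grigorchuk asked whether intermediate growth occurs in the other two classes. See \cite{Gri14a,Gri14b}. Nekrashevych settled the simple case in \cite{Nek18}. To our knowledge, the residually finite hereditarily just-infinite case has remained open.

The classical members of this last class are $\mathbb{Z}$, the infinite dihedral group, and higher-rank arithmetic groups such as $\mathrm{PSL}_3(\mathbb{Z})$. Ershov and Jaikin-Zapirain found the first finitely generated torsion examples \cite{EJ13}. Their method gives no subexponential bound on growth. The torsion examples of Kionke and Schesler \cite{KS24} have positive first $\ell^2$-Betti number, and hence are not amenable.

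The main results of the paper are three theorems. The first answers Grigorchuk's question. Here $\alpha\approx0.7674$ is the exponent in Bartholdi's bound for the first Grigorchuk group, recalled in Theorem~\ref{thm:Grigorchuk}.

\begin{mainthm}[Existence theorem]
\label{thm:A}
There is a finitely generated residually finite hereditarily just-infinite group $G$ of intermediate growth. It can be chosen to be a torsion group with
\[
\liminf_{n\to\infty}\frac{\log\log v_G(n)}{\log n}\leq\alpha.
\]
\end{mainthm}

Thus intermediate growth occurs in all three classes of the trichotomy. The second result shows that hereditary just-infiniteness places no restriction on finitely generated subgroups.

\begin{mainthm}[Embedding theorem]
\label{thm:B}
Every finitely generated residually finite group $H$ embeds in a finitely generated residually finite hereditarily just-infinite group $G$ whose profinite completion is a product of finite alternating groups, in such a way that the following hold.
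\begin{enumerate}[label=\textup{(\roman*)}]
\item If $H$ has subexponential growth, then $G$ has intermediate growth.
\item If $H$ is amenable, then $G$ is amenable.
\item If $H$ is torsion, then $G$ is torsion.
\end{enumerate}
\end{mainthm}

The proof retains a finite quotient at every stage of an induction. Discarding these quotients instead gives the third result. Its analogue for residually finite amenable groups is due to Kionke and Schesler \cite{KS23}.

\begin{mainthm}[Simple overgroups]
\label{thm:C}
Every finitely generated residually finite group of subexponential growth embeds in a finitely generated simple group of intermediate growth.
\end{mainthm}

Our construction shares a viewpoint and some terminology with Kuang's study of AF-by-discrete groupoids \cite{Kua26}. There, an element is analyzed through the finitely many places where it leaves a regular core, and its behavior at those places is recorded by returns in a group of germs \cite[Section~3]{Kua26}. The same paper shows that every finite set of relations among returns may lift even when the whole group does not, and it examines a Houghton action from this point of view \cite[Section~10]{Kua26}. These ideas serve there to compute homological invariants. Similar notions appear in our construction of groups. We work with finite tiles whose boundaries carry returns in a fixed group $L\geq H$. A short relation with trivial returns survives every way of connecting copies of the tile (Lemma~\ref{lem:lifting}). Consequently, we may examine one infinite inflation, retain finitely many of its relations, and then continue with a finite inflation. No theorem of \cite{Kua26} is assumed.

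The main difficulty is the choice of the infinite inflation. The natural candidate is a wreath product of a group of intermediate growth with a finite permutation group. Its base is a direct product of finitely generated infinite groups, and finitely many relations express this fact. Retaining enough relations to bound the growth may then retain the product decomposition as well. We therefore join the different infinite fibers at finitely many points, as the rays are joined in a Houghton group \cite{Hou78}. Few trajectories meet these points, so the growth remains subexponential. On the other hand, the corresponding finite inflations carry full alternating groups. To achieve this while preserving the earlier finite quotients, we use boundary components consisting of several points and twist them by right translations.

Several ingredients have earlier sources. Controlling growth or amenability along a rapidly converging sequence of marked groups goes back to Grigorchuk \cite{Gri84}. See also \cite{Ers06,KP13}. The count of trajectories through a point is the inverted-orbit method of Bartholdi and Erschler \cite{BE12}, and their embedding theorem \cite{BE14} places generators at distant points with identical neighborhoods. Finitely generated dense subgroups of products of alternating groups appear in \cite{Neu37} and in the telescopes of \cite{KS23}. Those groups contain the direct sum of the factors, whereas ours meet it trivially.

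The paper is organized as follows. Section~\ref{sec:preliminaries} collects commutator identities and the required facts about the Grigorchuk group. Section~\ref{sec:tiles} introduces tiles and proves the lifting lemma. Section~\ref{sec:model} studies growth and normal closures in the infinite model of a tile. Section~\ref{sec:next} constructs the next tile, and Section~\ref{sec:limit} proves Theorems~\ref{thm:A} and~\ref{thm:B}. Section~\ref{sec:applications} proves Theorem~\ref{thm:C} and lists the remaining questions.

\section{Preliminaries}
\label{sec:preliminaries}
Groups act on the left, and $[g,h]=ghg^{-1}h^{-1}$. For a subgroup $K$, we write $\langle w^K\rangle$ for the subgroup generated by the conjugates $kwk^{-1}$, $k\in K$. A group is \emph{perfect} if it is generated by commutators.

\subsection{Trajectories and charts}
Let a group with a finite symmetric generating set $S$ act on a set $Y$. The \emph{trajectory} of $y\in Y$ under a word $w=s_n\cdots s_1$ is the sequence $y,s_1y,\ldots,wy$. It is determined by $w$ and its value at any one time. Distances in $Y$ are measured in the orbital graph.

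\begin{defn}[Chart]
Let $Y'$ be another set with an action of the same group, and let $U\subseteq Y$. A \emph{chart} is an injection $\phi:U\to Y'$ such that $\phi(sy)=s\phi(y)$ whenever $s\in S$ and $y,sy\in U$.
\end{defn}

A chart sends trajectories contained in $U$ to trajectories.

\subsection{Commutators and alternating groups}
We repeatedly use commutators to restrict an action to an invariant subset.

\begin{lemma}
\label{lem:restriction}
Let $L$ be perfect, and let $\beta,\beta':L\to\Sym(X)$ be actions that preserve a subset $E$ and agree on it. Suppose that every point outside $E$ is fixed by $\beta(L)$ or by $\beta'(L)$. Then $\langle\beta(L),\beta'(L)\rangle$ contains, for every $l\in L$, the permutation equal to $\beta(l)$ on $E$ and to the identity elsewhere.
\end{lemma}
\begin{proof}
The two actions have disjoint supports on $X\setminus E$. Hence $[\beta(l),\beta'(l')]$ equals $\beta([l,l'])$ on $E$ and is the identity elsewhere. The commutators generate $L$.
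\end{proof}

We also recall an elementary fact. Given a permutation group $V$ on a finite set $X$, join two points if they lie in the support of a $3$-cycle belonging to $V$. The components of this graph are permuted by $V$. If the graph is connected, then $V\geq\Alt(X)$.

\subsection{Balanced tuples}
The next lemma replaces $H$ by a perfect group. Its proof uses the cancellation of labels with zero abelianized sum, as in \cite[Section~7]{Kua26}. A related embedding in a derived subgroup appears in \cite{BE14}.

\begin{lemma}
\label{lem:perfect}
Every finitely generated group $H$ embeds in a finitely generated perfect subgroup of $H\wr\Alt(n)=H^n\rtimes\Alt(n)$ for some $n\geq5$.
\end{lemma}
\begin{proof}
Let $e$ be the order of the torsion subgroup of $H^{\ab}$. Choose $t_1,\ldots,t_k\in H$ and homomorphisms $f_1,\ldots,f_k:H\to\mathbb{Z}$ with $e[h]=\sum_i ef_i(h)[t_i]$ in $H^{\ab}$ for all $h\in H$. Put $n=\max\{5,e+k\}$. The map
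\[
h\longmapsto\bigl(\underbrace{h,\ldots,h}_{e},\,t_1^{-ef_1(h)},\ldots,t_k^{-ef_k(h)},\,1,\ldots,1\bigr)
\]
embeds $H$ in the group of \emph{balanced} tuples, those whose coordinates sum to zero in $H^{\ab}$.

Let $L_0$ be generated by $\Alt(n)$ and its conjugates by $(s,1,\ldots,1)$, where $s$ ranges over a finite generating set of $H$. It is finitely generated and perfect. For $i\neq j$, let $D_{ij}(h)$ have $h$ in coordinate $i$, $h^{-1}$ in coordinate $j$, and identities elsewhere. Let $H_0$ be the set of $h$ such that all $D_{ij}(h)$ lie in $L_0$. It is closed under inverses. It contains the generators $s$, since $D_{1j}(s)=[(s,1,\ldots,1),\sigma]$ when $\sigma(1)=j$. For distinct $i,j,j'$, the commutator $[D_{ij}(g),D_{ij'}(h)]$ has $[g,h]$ in coordinate $i$ and identities elsewhere. The tuples $D_{ij}(gh)$ and $D_{ij}(g)D_{ij}(h)$ differ by $[h^{-1},g^{-1}]$ in coordinate $j$. Therefore $H_0$ is closed under products, and $H_0=H$. It follows also that $L_0\geq[H,H]^n$.

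Multiplication by elements $D_{1j}(h)$ reduces any balanced tuple to one supported in the first coordinate. That coordinate then lies in $[H,H]$. Thus $L_0$ contains every balanced tuple.
\end{proof}

\subsection{An auxiliary action}
Let $\Gamma$ be the first Grigorchuk group, acting faithfully on $\{0,1\}^{\omega}$ by automorphisms of the binary tree. Let $T$ be its standard generating set of four involutions, and put $\xi=1^\omega$. We use the following published results.

\begin{thm}
\label{thm:Grigorchuk}
Put $\alpha=\log2/\log(2/r)$, where $r$ is the real root of $x^3+x^2+x-2$. There is a constant $\kappa$ such that the following hold for $n\geq1$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The group $\Gamma$ is torsion, is transitive on every level, and has intermediate growth \cite{Gri80,Gri84}. Moreover, $\log v_\Gamma(n)\leq\kappa n^\alpha$ \cite{Bar98}.
\item All sufficiently deep sections of any element of $\Gamma$ lie in $T\cup\{1\}$ \cite{Gri84}. The orbital graph of $\xi$ is a half-line with loops and multiple edges \cite{BG00}.
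\item For every word of length at most $n$ in $T$, at most $\kappa n^\alpha$ points have a trajectory passing through $\xi$ \cite[Section~4]{BE12}.
\end{enumerate}
\end{thm}

Item (iii) is the bound on inverted orbits. By (ii), the group of germs at $\xi$ is finite. In other words, the elements acting trivially near $\xi$ form a subgroup of finite index in the stabilizer of $\xi$.

We need a version of this action that is generated by finite perfect groups and whose balls repeat in finite actions.

\begin{lemma}
\label{lem:auxiliary}
There are a torsion group $\Lambda$, homomorphisms $\gamma_1,\ldots,\gamma_5:\Alt(5)\to\Lambda$ such that the union $\Sigma$ of their images generates $\Lambda$, a faithful $\Lambda$-set $\Delta$, a point $\eta\in\Delta$, and a constant $\kappa$ with the following properties. Here $\Delta_n$ is the ball of radius $n\geq1$ about $\eta$ with respect to $\Sigma$.
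\begin{enumerate}[label=\textup{(\roman*)}]
\item We have $\log v_\Lambda(n)\leq\kappa n^\alpha$ and $|\Delta_n|\leq\kappa n$.
\item For every word of length at most $n$ in $\Sigma$, at most $\kappa n^\alpha$ points have a trajectory passing through $\eta$.
\item For all $R$ and $N$, there are a finite transitive $\Lambda$-set $X$ and $N$ charts $\Delta_R\to X$ with pairwise disjoint images.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose points $\xi_k\to\xi$ in pairwise distinct $\Gamma$-orbits. After passing to a subsequence, the indicator functions of their stabilizers converge pointwise to that of a subgroup $\Gamma_0$. This subgroup fixes $\xi$ and contains every element acting trivially near $\xi$. Hence $\Gamma/\Gamma_0\to\Gamma\xi$ has finite fibers of constant size. In particular, balls about the base coset grow at most linearly, and Theorem~\ref{thm:Grigorchuk}(iii) holds for this coset with a larger constant. The action on $\Gamma/\Gamma_0$ is faithful, since $\Gamma\xi$ is dense.

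Fix $R$ and $N$. For large $k$, the stabilizer of $\xi_k$ agrees with $\Gamma_0$ on elements of length at most $2R+1$. Then $g\Gamma_0\mapsto g\xi_k$, $|g|\leq R$, is a chart on the $R$-ball about the base coset. Different values of $k$ give disjoint images. Take $N$ such charts and project them to a level of the tree that separates all points in their images. We obtain $N$ charts with disjoint images in a finite transitive $\Gamma$-set.

Write $T\cup\{1\}=\{t_1,\ldots,t_5\}$. Let $\gamma_i$ be the standard inclusion $\Alt(5)\to\Gamma\wr\Alt(5)$ conjugated by $(t_i,1,1,1,1)$, and let $\Lambda$ be generated by the five images. For a $\Gamma$-set $Y$, the element $\gamma_i(\sigma)$ sends $(j,y)\in\{1,\ldots,5\}\times Y$ to $(\sigma j,t_iy)$ if exactly one of $j,\sigma j$ equals $1$, and to $(\sigma j,y)$ otherwise. Thus $\Lambda$ is transitive on this product whenever $\Gamma$ is transitive on $Y$.

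Put $\Delta=\{1,\ldots,5\}\times\Gamma/\Gamma_0$ and $\eta=(1,\Gamma_0)$. Once a word of length at most $n$ in $\Sigma$ and the initial value of $j$ are fixed, the second coordinate follows a fixed word of length at most $n$ in $T$. This gives (ii), the bound on $|\Delta_n|$, and $v_\Lambda(n)\leq60\,v_\Gamma(n)^5$. Taking the product of the preceding charts with the identity on $\{1,\ldots,5\}$ gives (iii).
\end{proof}

\section{Tiles, boundary returns, and finite relations}
\label{sec:tiles}
Throughout Sections~\ref{sec:tiles}--\ref{sec:next}, let $L$ be a perfect group with a finite symmetric generating set $S_L$ and an epimorphism $\pi:L\to\Alt(5)$. Let $A$ be a finite perfect group, and put
\[
F=L*A,\qquad S=S_L\cup A.
\]
The group $F$ is perfect. Lengths in $F$ and its quotients refer to $S$.

\subsection{Returns and inflations}
We first record what a word does while its trajectory lies in a marked set.

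\begin{defn}[Return]
Let $Y$ be an $F$-set and let $D\subseteq Y$ be $L$-invariant. Let $A$ act on $Y\times L$ through the first coordinate, and for $l\in L$ put
\[
l(y,x)=\begin{cases}(ly,lx),&y\in D,\\(ly,x),&y\notin D.\end{cases}
\]
This defines an action of $F$. The \emph{return} $\Ret_D(w,y)\in L$ is given by $w(y,x)=(wy,\Ret_D(w,y)x)$.
\end{defn}

Thus the return is the product of the letters from $S_L$ that are applied while the trajectory of $y$ is in $D$.

\begin{defn}[Tile and inflation]
A \emph{tile} $\T$ consists of a finite $F$-set $\Omega$, a nonempty finite $L$-set $D$, and finitely many $L$-equivariant injections $\iota_i:D\to\Omega$, $i\in I$, with pairwise disjoint images. These images are the \emph{boundary components}, and their union is the \emph{boundary}.

A \emph{connector} consists of a set $\Xi$ and an action of $L$ on $I\times\Xi$. It defines an action $\rho$ of $L$ on $\Omega\times\Xi$ by
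\[
\rho(l)(\iota_i(d),x)=(\iota_{i'}(d),x'),\qquad (i',x')=l(i,x),
\]
with all other points fixed. For $w\in F$, write $\overline w$ for its action on $\Omega$, and also for the action on $\Omega\times\Xi$ through the first coordinate. The associated \emph{inflation} is the action of $F$ on $\Omega\times\Xi$ in which $a\in A$ acts as $\overline a$ and $l\in L$ acts as $\overline l\rho(l)$.
\end{defn}

Equivariance of the maps $\iota_i$ shows that $\overline l$ commutes with $\rho(l')$ for all $l,l'\in L$. Hence the inflation is well defined. If the trajectory of $\omega\in\Omega$ under $w$ avoids the boundary, then $w(\omega,x)=(\overline w\omega,x)$ in every inflation.

\subsection{Lifting finite relations}
If all boundary components have the same large neighborhood, then a short word acts according to its returns, whatever connector is used.

\begin{lemma}[Lifting lemma]
\label{lem:lifting}
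Let $\T$ be a tile whose $L$-set $D$ is an $L$-invariant subset of an $F$-set $Y$. Suppose that the maps $\iota_i$ extend to charts $U\to\Omega$ with pairwise disjoint images, where $U\subseteq Y$ contains the $R$-neighborhood of $D$. Let $w\in F$ have length at most $R$ and act trivially on $Y$ and on $\Omega$. Suppose that, for some $l\in L$,
\[
\Ret_D(w,y)=l\quad(y\in D),\qquad \Ret_D(w,y)=1\quad(y\notin D).
\]
Then $w$ acts as $\rho(l)$ in every inflation of $\T$.
\end{lemma}
\begin{proof}
Write $w=s_n\cdots s_1$ with $n\leq R$, and put $w_k=s_k\cdots s_1$. Fix $(\omega,x)\in\Omega\times\Xi$. If the trajectory of $\omega$ in $\Omega$ avoids the boundary, then both $w$ and $\rho(l)$ fix $(\omega,x)$.

Otherwise, $\overline{w_j}\omega=\iota_i(d)$ for some $j,i,d$. Put $y=w_j^{-1}d$. The trajectory of $y$ lies in $U$, and its image under $\iota_i$ is the trajectory of $\omega$. In particular, $\omega=\iota_i(y)$. We claim that in the inflation
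\begin{equation}
\label{eq:lifting}
w_k(\omega,x)=(\iota_{i_k}(w_ky),x_k),\qquad (i_k,x_k)=\Ret_D(w_k,y)(i,x).
\end{equation}
The charts are injective and have disjoint images, so $\iota_{i_k}(w_ky)$ is a boundary point exactly when $w_ky\in D$. The next letter therefore acts on $(i_k,x_k)$ exactly when it contributes to the return. Moreover, $\overline{s_{k+1}}\iota_{i'}(w_ky)=\iota_{i'}(w_{k+1}y)$ for every $i'$. This proves~\eqref{eq:lifting} by induction. For $k=n$, we have $wy=y$, and the hypothesis on returns gives $w(\omega,x)=\rho(l)(\omega,x)$.
\end{proof}

\subsection{Admissible tiles}
For a finite group $B$ and a finite quotient $C$ of $L$, put
\[
J(B,C)=\bigl(B^5\times\{1,\ldots,5\}\bigr)\sqcup C,\qquad
I(B,C)=\{0,1,\ldots,5\}\sqcup J(B,C).
\]
The group $L$ acts on $J(B,C)$ by $l(\mathbf b,k)=(\mathbf b,\pi(l)k)$ and by left multiplication on $C$. Define the \emph{twist} $g_i\in B$ to be $b_k$ when $i=((b_1,\ldots,b_5),k)$, and to be $1$ for all other $i\in I(B,C)$. Component $0$ will record returns, components $1,\ldots,5$ will carry $\Lambda$, and the components in $J(B,C)$ will be used for gluing.

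\begin{defn}[Admissible tile]
\label{def:admissible}
A tile is \emph{admissible of type $(B,C)$} if $I=I(B,C)$ and the following hold.
\begin{enumerate}[label=\textup{(T\arabic*)}]
\item We have $\Omega=Z\times B$, and the image $Q$ of $F$ in $\Sym(\Omega)$ is $\Alt(Z)\times B$, where $B$ acts by left multiplication.
\item There are a subgroup $P\leq B$ with $\bigcap_{b\in B}bPb^{-1}=1$ and maps $z_i:D\to Z$ such that
\[
P\subseteq D\subseteq B,\qquad \iota_i(d)=(z_i(d),dg_i),\qquad z_i^{-1}(z_i(1))=P.
\]
\item The sets $z_i(D)$ are pairwise disjoint, and their union $\partial Z$ satisfies $|Z|\geq2|\partial Z|+2$.
\item For every $l\in S_L$, some $u_l\in F$ acts as $\rho(l)$ in every inflation.
\end{enumerate}
\end{defn}

In particular, $Z$ is an $F$-set with $|Z|>7$, and $B$ is a quotient of $F$. We regard $Q$ as acting on each $\Omega\times\Xi$ through the first coordinate. By (T3), for every $E\subseteq\partial Z$ there is $\sigma_E\in\Alt(Z)$ that fixes $E$ pointwise and moves $\partial Z\setminus E$ into $Z\setminus\partial Z$. The two spare points allow us to correct the parity.

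\begin{lemma}
\label{lem:generation}
In every inflation of an admissible tile, the image of $F$ is $\langle Q,\rho(L)\rangle$. If $E\subseteq\partial Z$ and $E\times B\times\Xi$ is $\rho(L)$-invariant, then this image contains the restriction of each $\rho(l)$ to $E\times B\times\Xi$, extended by the identity.
\end{lemma}
\begin{proof}
The image contains $\rho(L)$ by (T4). Hence it contains $\overline l$ for $l\in L$, as well as $\overline a$ for $a\in A$. These elements generate $Q$, which proves the first assertion. For the second, apply Lemma~\ref{lem:restriction} to $\rho$ and $\sigma_E\rho\sigma_E^{-1}$.
\end{proof}

\section{The infinite model of a tile}
\label{sec:model}
Fix an admissible tile $\T$ of type $(B,C)$, with the notation of Definition~\ref{def:admissible}. We associate to it an infinite group in which both growth and certain normal closures can be controlled.

\subsection{Plain and glued inflations}
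Let $X$ be a $\Lambda$-set. The \emph{plain inflation} $\T[X]$ is given by the connector
\[
l(i,x)=\bigl(i,\gamma_i(\pi(l))x\bigr)\qquad(1\leq i\leq5),
\]
with all other pairs fixed. This connector does not permute the boundary components. Hence the action has the form
\begin{equation}
\label{eq:plain}
w(\omega,x)=(\overline w\omega,\psi_\omega(w)x),
\end{equation}
where the elements $\psi_\omega(w)\in\Lambda$ do not depend on $X$ and belong to $\Sigma$ when $w\in S$. They define a homomorphism $\psi:F\to\Lambda^\Omega\rtimes Q$.

For $\theta\in X$, the \emph{glued inflation} $\T[X,\theta]$ is obtained by setting, in addition, $l(j,\theta)=(lj,\theta)$ for $j\in J(B,C)$. Each generator acts in the same way on $\T[X]$ and $\T[X,\theta]$ outside the finite set $\Omega\times\{\theta\}$. In both inflations, a generator moves the second coordinate by distance at most one.

The set $D_0=\iota_0(D)\times\{\eta\}$ is $L$-invariant in $\T[\Delta]$. Its returns define an action of $F$ on $\T[\Delta]\times L$.

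\begin{defn}[Model group]
The \emph{model group} $W(\T)$ is the image of $F$ in its action on
\[
\bigl(\T[\Delta]\times L\bigr)\sqcup\T[\Delta,\eta].
\]
\end{defn}

This action is itself an inflation, with $\Xi=(\Delta\times L)\sqcup\Delta$. On the first part, the connector is the plain one on the coordinate $\Delta$, together with $l(0,\eta,x)=(0,\eta,lx)$. Since $\Delta$ is faithful, $\psi$ factors through $W(\T)$. In particular, there is an epimorphism $W(\T)\to Q$. It is the identity on the subgroup $Q$ and kills $\rho(L)$.

\subsection{Growth from the exceptional trajectories}
An element of the model group differs from its plain action only along the trajectories that meet $\Omega\times\{\eta\}$.

\begin{prop}
\label{prop:growth}
Put $W=W(\T)$. If $L$ is amenable, torsion, or of subexponential growth, then $W$ has the same property. If $L$ is finite, then $\log v_W(n)=O(n^\alpha\log n)$.
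\end{prop}
\begin{proof}
For a word $w$ of length at most $n$, let $V(w)$ be the set of points of $\T[\Delta]$ whose trajectory meets $\Omega\times\{\eta\}$. For each initial $\omega$, the second coordinate follows a fixed word in $\Sigma$. Lemma~\ref{lem:auxiliary} therefore gives
\[
|V(w)|\leq k:=\lceil\kappa|\Omega|n^\alpha\rceil,\qquad V(w)\subseteq\Omega\times\Delta_n.
\]
Outside $V(w)$, the return of $w$ is trivial and its glued action agrees with its plain action. Consequently, the kernel of $W\to\psi(F)$ embeds in the product of $\bigoplus_{\Omega\times\Delta}L$ with the group of finitely supported permutations of $\Omega\times\Delta$. The group $\psi(F)$ is torsion and has subexponential growth, so it is amenable. This proves the assertions about amenability and torsion.

The image of $w$ in $W$ is determined by four data: $\psi(w)$, the set $V(w)$, the bijection $V(w)\to\psi(w)V(w)$ induced by the glued action, and the returns at the points of $V(w)$. The first three can be chosen in at most
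\[
|Q|\,v_\Lambda(n)^{|\Omega|}\cdot(\kappa|\Omega|n+1)^k\cdot k!=\exp\bigl(O(n^\alpha\log n)\bigr)
\]
ways. If $L$ is finite, the returns contribute a further factor of at most $|L|^k$.

Suppose that $L$ has subexponential growth, and fix $\varepsilon>0$. Choose $c\geq1$ with $v_L(j)\leq ce^{\varepsilon j}$ for all $j\geq0$. Each letter of $w$ contributes to the returns of at most $|D|$ points. The lengths of the returns thus have sum at most $|D|n$. Choosing first these lengths and then the elements gives at most $(|D|n+1)^kc^ke^{\varepsilon|D|n}$ possibilities. Hence $\limsup_n\frac1n\log v_W(n)\leq\varepsilon|D|$, and $\varepsilon$ is arbitrary.
\end{proof}

\subsection{Normal closures}
Motion away from the boundary is enough to produce a subgroup of finite index.

\begin{defn}[Interior motion]
A word $w$ has \emph{interior motion} in $\T$ if there is a set $Z^\circ\subseteq Z$ of at least four points such that the trajectories of all its points under $w$ avoid $\partial Z$, and $w$ moves some point of $Z^\circ$.
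\end{defn}

\begin{prop}
\label{prop:closure}
Let $K=\ker(F\to B)$. If $w$ has interior motion in $\T$, then the image of $\langle w^K\rangle$ in $W(\T)$ contains the image of $K$.
\end{prop}
\begin{proof}
We work in $W=W(\T)$. Let $M$ and $N$ be the images of $K$ and $\langle w^K\rangle$. Then $M=\ker(W\to B)$, and $M$ normalizes $N$. By Lemma~\ref{lem:generation}, the subgroup generated by $\Alt(Z)$ and the groups $q\rho(L)q^{-1}$, $q\in Q$, is normal in $W$, and its product with $B$ is $W$. It is contained in $M$, while $M\cap B=1$. Hence it equals $M$.

Choose $z\in Z^\circ$ with $wz\neq z$, and a $3$-cycle $\sigma\in\Alt(Z^\circ)$ whose support contains $z$ but not $wz$. The element $\overline w^{\,-1}w$ fixes $Z^\circ\times B\times\Xi$ pointwise, and so commutes with $\sigma$. Therefore
\[
[w,\sigma]=[\overline w,\sigma]\in\Alt(Z)\setminus\{1\}.
\]
This element lies in $N$, since $\sigma\in M$. The simple group $\Alt(Z)$ normalizes $N$, and thus $\Alt(Z)\leq N$.

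Fix $q\in Q$, and put $\beta=q\rho q^{-1}$ and $\tau=q\sigma_\varnothing q^{-1}\in\Alt(Z)$. The element $\tau$ moves the support of $\beta$ off itself. Since $\tau\in N$ and $\beta(L)\leq M$, we obtain
\[
\beta([l,l'])=\bigl[[\beta(l),\tau],\beta(l')\bigr]\in N\qquad(l,l'\in L).
\]
As $L$ is perfect, $\beta(L)\leq N$. Hence $M\leq N$.
\end{proof}

\section{Finite inflation and the next tile}
\label{sec:next}
We retain the admissible tile $\T$. The next tile will be obtained from a finite glued inflation.

\subsection{The alternating group of a glued inflation}
The twists in (T2) allow us to separate the points of a boundary component.

\begin{lemma}
\label{lem:alternating}
Let $X$ be a finite transitive $\Lambda$-set and let $\theta\in X$. The image of $F$ in its action on $\T[X,\theta]$ is $\Alt(\Omega\times X)$.
\end{lemma}
\begin{proof}
Let $V=\langle Q,\rho(L)\rangle$ be this image. The group $Q$ is transitive on each $\Omega\times\{x\}$, and the components $1,\ldots,5$ realize the action of $\Sigma$ on the second coordinate. Hence $V$ is transitive.

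Fix distinct $y_1,\ldots,y_5\in Z$ and arbitrary $h_1,\ldots,h_5\in B$. For $E\subseteq B$, let $\beta_E$ be the action of $L$ given by
\[
\beta_E(l)(y_k,xh_k,\theta)=(y_{\pi(l)k},xh_{\pi(l)k},\theta)\qquad(x\in E,\ 1\leq k\leq5),
\]
with all other points fixed. We show that $\beta_{bPb^{-1}}(L)\leq V$ for every $b\in B$.

Put $\mathbf b=(b^{-1}h_1,\ldots,b^{-1}h_5)$ and $y_k'=z_{(\mathbf b,k)}(1)$. By (T2) and (T3), the boundary points with first coordinate $y'_k$ are exactly
\[
\iota_{(\mathbf b,k)}(p)=(y'_k,pb^{-1}h_k),\qquad p\in P.
\]
Thus Lemma~\ref{lem:generation} applies to $\{y_1',\ldots,y_5'\}$. The resulting restriction of $\rho(l)$ permutes the points $(y_k',pb^{-1}h_k,\theta)$ by acting on $k$, and fixes everything else. Choose $\tau\in\Alt(Z)$ with $\tau y'_k=y_k$ for all $k$. Conjugation by $(\tau,b)\in Q$ turns this restriction into $\beta_{bPb^{-1}}(l)$, as required.

By Lemma~\ref{lem:restriction}, the family of sets $E$ with $\beta_E(L)\leq V$ is closed under intersections. The conjugates of $P$ intersect trivially, and hence $\beta_{\{1\}}(L)\leq V$. Thus $V$ contains the alternating group on any five points of $\Omega\times\{\theta\}$ with distinct $Z$-coordinates.

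It follows that $\Omega\times\{\theta\}$ lies in one component of the graph of $3$-cycles of $V$. This component is preserved by $Q$. It is also preserved by $\rho(L)$, which fixes the points $(\omega,\theta)$ with $\omega$ outside the boundary. By transitivity, it is all of $\Omega\times X$. Hence $V\geq\Alt(\Omega\times X)$, and equality holds because $F$ is perfect.
\end{proof}

\subsection{The inductive step}
We now transfer any finite set of relations from the model group to all inflations of a new tile.

\begin{prop}
\label{prop:next}
Let $C'$ be a finite quotient of $L$. For every sufficiently large $R$, there is an admissible tile $\T'$ of type $(Q,C')$, with underlying $F$-set $\Omega'=Z'\times Q$, such that the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Every word of length at most $R$ that is trivial in $W(\T)$ acts trivially in every inflation of $\T'$.
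\item Every word of length at most $R$ that is nontrivial in $Q$ has interior motion in $\T'$.
\item Every $l\in L$ that is nontrivial in $C$ acts nontrivially on $Z'$.
\end{enumerate}
If $B=1$, there is also an admissible tile of type $(1,C')$ satisfying \textup{(i)--(iii)}.
\end{prop}
\begin{proof}
Apply Lemma~\ref{lem:generation} to the inflation defining $W(\T)$, with $E=z_0(D)$. For each $l\in S_L$, we obtain $u'_l\in F$ that acts trivially on $\T[\Delta]$ and $\T[\Delta,\eta]$, has return $l$ at the points of $D_0$, and has trivial return elsewhere. Let $R$ be at least the length of every $u'_l$.

\emph{The finite action.} Put $I'=I(Q,C')$. By Lemma~\ref{lem:auxiliary}(iii), choose a finite transitive $\Lambda$-set $X$ with $|X|\geq2|I'|+2$ and charts
\[
\phi_i:\Delta_R\longrightarrow X,\qquad i\in I'\sqcup\{*,\circ\},
\]
with pairwise disjoint images. Put $\theta_i=\phi_i(\eta)$ and $Z'=\T[X,\theta_*]$. Let $F$ act diagonally on $\Omega'=Z'\times Q$, using left multiplication by $\overline w$ on $Q$. By Lemma~\ref{lem:alternating}, its image is a subdirect product of $\Alt(Z')$ and $Q$. The first group is simple and has order greater than $|\Omega|!\geq|Q|$. The two groups therefore have no common nontrivial quotient, and the image is $\Alt(Z')\times Q$. This gives (T1).

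We claim that
\begin{equation}
\label{eq:finite-relations}
\begin{gathered}
\text{a word $w$ of length at most $R$ that acts trivially on}\\
\text{$\T[\Delta]$ and $\T[\Delta,\eta]$ acts trivially on $\Omega'$.}
\end{gathered}
\end{equation}
Indeed, $\psi(w)=1$, so $w$ is trivial in $Q$ and on $\T[X]$. A trajectory in $Z'$ that avoids $\Omega\times\{\theta_*\}$ is a trajectory in $\T[X]$, and hence is closed. Suppose instead that it passes through $(\omega,\theta_*)$. The trajectory in $\T[\Delta,\eta]$ passing through $(\omega,\eta)$ at the same time is closed and stays in $\Omega\times\Delta_R$. On this set, $\mathrm{id}\times\phi_*$ is a chart from $\T[\Delta,\eta]$ to $Z'$. The given trajectory is its image, and so is closed. This proves~\eqref{eq:finite-relations}.

\emph{The boundary.} Put $\omega_0=\iota_0(1)$. In the notation of~\eqref{eq:plain}, let $F$ act on $Y=Q\times\Delta$ by
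\[
w(q,\delta)=(\overline wq,\psi_{q\omega_0}(w)\delta).
\]
The map $p:Y\to\T[\Delta]$, $p(q,\delta)=(q\omega_0,\delta)$, is equivariant. Put $D'=\{q\in Q:q\omega_0\in\iota_0(D)\}$, and identify $D'$ with the $L$-invariant set $D'\times\{\eta\}=p^{-1}(D_0)$. Then
\begin{equation}
\label{eq:return-pullback}
\Ret_{D'}(w,y)=\Ret_{D_0}(w,p(y)).
\end{equation}
The set $U=Q\times\Delta_R$ contains the $R$-neighborhood of $D'$. For $i\in I'$, with twist $g_i\in Q$, define
\[
\iota'_i:U\longrightarrow\Omega',\qquad
\iota'_i(q,\delta)=\bigl((q\omega_0,\phi_i(\delta)),\,qg_i\bigr).
\]
These maps are injective and have disjoint images. They are charts, since $\phi_i$ is a chart whose image avoids $\theta_*$, and right multiplication by $g_i$ commutes with the action on $Q$. Their restrictions to $D'$ are therefore $L$-equivariant and define a tile $\T'$.

Here $z'_i(q)=(q\omega_0,\theta_i)$. Condition (T2) holds with $P'$ the stabilizer of $\omega_0$ in $Q$. Its conjugates intersect trivially, because $Q$ is faithful and transitive on $\Omega$. The sets $z_i'(D')\subseteq\Omega\times\{\theta_i\}$ are disjoint, and $|X|\geq2|I'|+2$ gives (T3).

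\emph{The relations.} A word trivial on $\T[\Delta]$ is trivial on $Y$. By~\eqref{eq:finite-relations} and~\eqref{eq:return-pullback}, Lemma~\ref{lem:lifting} applies to each $u'_l$. This gives (T4). The same lemma, with $l=1$, gives (i).

For (ii), put $Z^\circ=\Omega\times\{\theta_\circ\}\subseteq Z'$. Trajectories of length at most $R$ starting in this set remain in $\Omega\times\phi_\circ(\Delta_R)$. They avoid both $\partial Z'$ and $\Omega\times\{\theta_*\}$. Hence $w$ changes their first coordinate by $\overline w$, and it moves a point of $Z^\circ$ when $\overline w\neq1$.

For (iii), an element $l\in L$ sends $\iota_j(D)\times\{\theta_*\}$ to $\iota_{lj}(D)\times\{\theta_*\}$ for $j\in C$. These sets are disjoint when $l$ is nontrivial in $C$.

\emph{The case $B=1$.} Now $D$ and $D_0$ are single points. To obtain a tile of type $(1,C')$, choose $X$ as above for $I'=I(1,C')$, and put
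\[
\Omega'=Z',\qquad Y=\T[\Delta],\qquad D'=D_0,\qquad
\iota'_i(\omega,\delta)=(\omega,\phi_i(\delta))\quad\text{on }\Omega\times\Delta_R.
\]
Condition (T1) is Lemma~\ref{lem:alternating}, and (T2) holds after identifying the point $D'$ with the trivial group. The proofs of (T3), (T4), and (i)--(iii) are unchanged, with $p$ the identity.
\end{proof}

\section{The limit group}
\label{sec:limit}
Let $H$ be finitely generated and residually finite. Take $L_0\geq H$ from Lemma~\ref{lem:perfect}, and put $L=L_0\times\Alt(5)$, with $\pi$ the second projection. The group $L$ is perfect, finitely generated, and residually finite. It is finite, torsion, amenable, or of subexponential growth whenever $H$ is. Choose finite quotients $C_1,C_2,\ldots$ of $L$ such that every nonidentity element is nontrivial in $C_m$ for all large $m$.

\subsection{The sequence of tiles}
Let $Z_1$ be a set with $2|I(1,C_1)|+2$ points. Put $A=\Alt(Z_1)$, and let $F=L*A$ act on $Z_1$ with $L$ acting trivially. Any $|I(1,C_1)|$ distinct points, taken as boundary components, define an admissible tile $\T_1$ of type $(1,C_1)$. In (T4), we take $u_l=l$.

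Suppose that $\T_m$ has been constructed. Write $Z_m$ and $Q_m$ for its set $Z$ and its group $Q$, and put $W_m=W(\T_m)$ and $K_m=\ker(F\to Q_m)$. We choose a radius $R_m$ as described below, and then obtain $\T_{m+1}$, of type $(Q_m,C_{m+1})$, from Proposition~\ref{prop:next}. Thus
\[
Q_m=\Alt(Z_1)\times\cdots\times\Alt(Z_m),\qquad K_1\geq K_2\geq\cdots.
\]

Let $\mathcal R_m$ be the set of elements of $F$ of length at most $R_m$ that are trivial in $W_m$. We take $R_m>R_{m-1}$, with $R_0=0$, large enough for Proposition~\ref{prop:next} and for the following requirements on every quotient $\overline F$ of $F$ in which $\mathcal R_m$ is trivial.
\begin{enumerate}[label=\textup{(R\arabic*)}]
\item If $m\geq2$, $|w|\leq R_{m-1}$, and $w\notin K_{m-1}$, then the image of $\langle w^{K_{m-1}}\rangle$ in $\overline F$ contains the image of $K_{m-1}$.
\item If $H$ has subexponential growth, then $\log v_{\overline F}(n_m)\leq n_m/m$ for some $n_m\geq m$. If $H$ is finite, then also $\log v_{\overline F}(n_m)\leq n_m^{\alpha+1/m}$.
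\item If $H$ is amenable, then $\overline F$ carries a probability measure $\mu$ with $\|s\mu-\mu\|_1<1/m$ for all $s\in S$.
\item If $H$ is torsion, then every element of $\overline F$ of length at most $m$ has finite order.
\end{enumerate}

Each requirement follows from finitely many relations of $W_m$, and so holds once $R_m$ is large. For (R1), there are only finitely many $w$. By Propositions~\ref{prop:next}(ii) and~\ref{prop:closure}, each generator of $K_{m-1}$ is equal in $W_m$ to a product of $K_{m-1}$-conjugates of $w^{\pm1}$. The group $K_{m-1}$ has finite index in $F$ and is finitely generated, so finitely many such equalities suffice.

The other three requirements use Proposition~\ref{prop:growth}. For (R2), choose $n_m$ satisfying the inequalities in $W_m$, and take $R_m\geq2n_m$. For (R3), choose a sufficiently invariant finite set $\Phi\subseteq W_m$ and lifts $\widetilde f\in F$ of its elements. Include the relations $s\widetilde f=\widetilde{sf}$ for $f,sf\in\Phi$, and let $\mu$ be the image of the uniform measure on the lifts. For (R4), include a positive power of every element of length at most $m$.

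Proposition~\ref{prop:next}(i) gives $\mathcal R_m\subseteq\mathcal R_{m+1}$. Since $Q_k$ is a quotient of $W_k$, we have
\begin{equation}
\label{eq:persistence}
\mathcal R_m\subseteq K_k\qquad(k\geq m).
\end{equation}

\subsection{Subgroups with a normalizer of finite index}
Define
\[
G=F\Big/\bigcap_{m\geq1}K_m\ \leq\ \prod_{m\geq1}\Alt(Z_m),
\]
and let $G_m=\ker(G\to Q_m)$. The group $G$ is finitely generated, residually finite, and infinite. By~\eqref{eq:persistence}, every $\mathcal R_m$ is trivial in $G$. Hence $G$ satisfies (R1)--(R4) for all $m$.

\begin{prop}
\label{prop:hji}
Every nontrivial subgroup $N\leq G$ whose normalizer has finite index contains $G_m$ for some $m$.
\end{prop}
\begin{proof}
Let $1\neq w\in G$. For all large $m$, we have $|w|\leq R_m$ and $w\notin G_m$. Requirement (R1) then gives
\begin{equation}
\label{eq:closure-limit}
G_m\leq\langle w^{G_m}\rangle.
\end{equation}
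A normal subgroup of finite index is nontrivial, since $G$ is infinite. By~\eqref{eq:closure-limit}, it contains $G_m$ for all large $m$. Applying this to the normal core of the normalizer of $N$, we see that $G_m$ normalizes $N$ for all large $m$. Now apply~\eqref{eq:closure-limit} to any nonidentity $w\in N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
A nontrivial normal subgroup of a subgroup of finite index has finite index by Proposition~\ref{prop:hji}. Thus $G$ is hereditarily just-infinite. The proposition also shows that every subgroup of finite index contains some $G_m$. The profinite completion of $G$ is therefore $\varprojlim Q_m=\prod_m\Alt(Z_m)$. By Proposition~\ref{prop:next}(iii) and the choice of the quotients $C_m$, the homomorphism $L\to G$ is injective. Hence $H$ embeds in $G$.

If $H$ has subexponential growth, then (R2) and submultiplicativity give
\[
\lim_{n\to\infty}\frac{\log v_G(n)}n=\inf_{n\geq1}\frac{\log v_G(n)}n=0.
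\]
The group $G$ has nonabelian finite simple quotients of unbounded order, so it is not virtually nilpotent. By Gromov's theorem \cite{Gro81}, its growth is not polynomially bounded. This proves (i). Assertion (ii) follows from (R3) and Reiter's criterion, and (iii) follows from (R4).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Take $H$ trivial in the preceding construction. Then $G$ is a residually finite hereditarily just-infinite torsion group of intermediate growth. The bound on the lower limit is the second inequality in (R2).
\end{proof}

\section{Applications and remaining questions}
\label{sec:applications}

\subsection{The number of examples}
The embedding theorem transfers the known variety of groups of intermediate growth to the hereditarily just-infinite class.

\begin{cor}
There are continuum many pairwise nonisomorphic finitely generated residually finite hereditarily just-infinite torsion groups of intermediate growth.
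\end{cor}
\begin{proof}
There are continuum many pairwise nonisomorphic finitely generated residually finite torsion groups of intermediate growth \cite{Gri84}. By Theorem~\ref{thm:B}, each embeds in a group as in the statement. A countable group has only countably many finitely generated subgroups.
\end{proof}

\subsection{Simple groups}
The last assertion of Proposition~\ref{prop:next} allows us to run the induction without keeping the earlier finite quotients.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Replace $H$ by $H\times\Gamma$, so that it has intermediate growth. Repeat the construction of Section~\ref{sec:limit}, taking every $\T_m$ of type $(1,C_m)$. Now $Q_m=\Alt(Z_m)$, and the subgroup $K$ in Proposition~\ref{prop:closure} is all of $F$. We may therefore replace (R1) by the requirement that every $w\notin K_{m-1}$ of length at most $R_{m-1}$ normally generates $\overline F$. The inclusion~\eqref{eq:persistence} remains valid.

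Let $G$ be the quotient of $F$ by the normal subgroup of elements lying in $K_m$ for all large $m$. Every $\mathcal R_m$ is trivial in $G$. A nonidentity element of $L$ lies outside $K_m$ for all large $m$, by Proposition~\ref{prop:next}(iii). Hence $H$ embeds in $G$. Together with (R2), this shows that $G$ has intermediate growth. If $w\in F$ is nontrivial in $G$, then $w\notin K_m$ for infinitely many $m$, and in particular for some $m$ with $|w|\leq R_m$. By the modified requirement (R1), its image normally generates $G$. Thus $G$ is simple.
\end{proof}

\subsection{Remaining questions}
The construction leaves three natural questions unanswered.

\paragraph{Growth at all scales.}
The estimate in Theorem~\ref{thm:A} holds along a sequence of radii. We do not prove a bound $v_G(n)\leq\exp(n^\beta)$ with $\beta<1$ for all large $n$, and we do not know whether a residually finite hereditarily just-infinite group of intermediate growth can satisfy one. Our results also do not decide the gap conjecture for this class.

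\paragraph{Groups with torsion at one prime.}
Our groups surject onto alternating groups of unbounded degree. Is there a finitely generated residually finite hereditarily just-infinite $p$-group of intermediate growth? A construction along the present lines would need a replacement for the simplicity of $\Alt(Z)$ in Proposition~\ref{prop:closure}.

\paragraph{Subgroups that are not residually finite.}
Residual finiteness of $H$ is necessary in Theorem~\ref{thm:B}. In Theorem~\ref{thm:C}, it is used only to realize $L$ on finitely many boundary components. We do not know whether that theorem holds for every finitely generated group of subexponential growth.

\end{document}
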